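\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{{\mathcal A}}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title{The non-abelian broken ray transform in domains with convex obstacles
and the Aharonov-Bohm effect.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Hermitian Yang-Mills potentials and Higgs fields in a strictly
convex domain of $\R^n$, $n\ge2$, with any finite number of disjoint strictly
convex obstacles. We prove that the gauge phase factors along broken rays
determine the gauge equivalence class. There is no condition on the position
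of the obstacles or on the size of the fields, and trapped rays are allowed.
As a consequence, the singularities of the hyperbolic Dirichlet-to-Neumann
operator determine the potentials up to a gauge transformation.
\end{abstract}

\section{Introduction.}

Let $\Omega_0\subset\R^n$, $n\ge2$, be a bounded domain, and let
$\Omega_1,\dots,\Omega_r$ be obstacles whose closures are disjoint and lie in
$\Omega_0$. All these domains are assumed to be strictly convex, by which we
mean that their boundaries are smooth with positive principal curvatures. Put
$\Omega=\Omega_0\setminus\bigcup_{j=1}^r\overline{\Omega_j}$. A {\it broken
ray} is a unit speed polygonal path $\gamma:[0,T]\to\overline\Omega$ with both
ends on $\p\Omega_0$, whose corners are nontangential specular reflections at
the obstacles.

Let $A=(A_1,\dots,A_n)$ and $\Phi$ be smooth Hermitian $m\times m$ matrices on
$\overline\Omega$: a Yang-Mills potential and a Higgs field. Along a broken
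ray consider the Cauchy problem
\begin{equation}\label{1.1}
i\frac{dc}{dt}=\big(\dot\gamma\cdot A(\gamma)+\Phi(\gamma)\big)c,\qquad
c(0)=I_m .
\end{equation}
The unitary matrix $c(\gamma)=c(T)$ is the {\it gauge phase factor}, and the
function $\gamma\mapsto c(\gamma)$ is the non-abelian broken ray transform of
$(A,\Phi)$. It is the same for two pairs related by
\begin{equation}\label{1.2}
A^{(2)}=g^{-1}A^{(1)}g-ig^{-1}\frac{\p g}{\p x},\qquad
\Phi^{(2)}=g^{-1}\Phi^{(1)}g,
\end{equation}
where $g$ belongs to the group $G_0(\Omega)$ of smooth unitary matrices on
$\overline\Omega$ equal to $I_m$ on $\p\Omega_0$. Our main result is the
converse.

\begin{theorem}\label{t1.1}
Suppose that $(A^{(1)},\Phi^{(1)})$ and $(A^{(2)},\Phi^{(2)})$ have the same
gauge phase factor along every broken ray. Then (\ref{1.2}) holds in
$\overline\Omega$ with some $g\in G_0(\Omega)$.
\end{theorem}

The gauge $g$ is single valued. Thus the data determine the holonomy around
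the obstacles, which produces the Aharonov-Bohm effect [AB], together with the
field itself. Wu and Yang [WY] describe a gauge class by the phase factors of
all closed paths. Theorem \ref{t1.1} says that the paths of classical
particles sent in from outside are enough.

Theorem \ref{t1.1} will follow from a linear statement. For $v\in S^{n-1}$
write
\[
X=v\cdot\frac{\p}{\p x},\qquad \A(x,v)=i\big(v\cdot A(x)+\Phi(x)\big).
\]

\begin{theorem}\label{t1.2}
Let $f(x,v)=f_0(x)+\sum_{j=1}^nv_jf_j(x)$, where
$f_j\in C^\infty(\overline\Omega;\C^m)$. Suppose that
\begin{equation}\label{1.3}
\int_0^Tc(t)^{-1}f(\gamma(t),\dot\gamma(t))\,dt=0
\end{equation}
for every broken ray. Then $f=(X+\A)p$ with
$p\in C^\infty(\overline\Omega;\C^m)$, $p|_{\p\Omega_0}=0$.
\end{theorem}

As an application consider the hyperbolic system
\begin{equation}\label{1.4}
\frac{\p^2u}{\p t^2}+\sum_{j=1}^n\Big(-i\frac{\p}{\p x_j}+A_j(x)\Big)^2u
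+V(x)u=0\quad\mbox{in }\Omega\times(0,\infty),
\end{equation}
with zero initial data and $u=0$ on the obstacles. Here $V$ is any smooth
matrix. The Dirichlet-to-Neumann (D-to-N) operator $\Lambda$ takes the values
of $u$ on $\p\Omega_0\times(0,\infty)$ to those of
$(\p_\nu+iA\cdot\nu)u$.

\begin{theorem}\label{t1.3}
Suppose that $\Lambda^{(1)}-\Lambda^{(2)}$ has a smooth Schwartz kernel. Then
there is $g\in G_0(\Omega)$ such that $A^{(1)},A^{(2)}$ are related by
(\ref{1.2}) and $V^{(2)}=g^{-1}V^{(1)}g$.
\end{theorem}

Our starting point is Eskin's paper [E], where the gauge class is recovered
from the exact D-to-N operator, for arbitrary obstacles and without the
Hermitian assumption. (For exact data at a single frequency see the recent
preprint [O].) It is shown in [E, Lemma 3.2] that $\Lambda$ determines the
phase factors along broken rays. These are used there only to glue together
local gauges obtained by unique continuation for (\ref{1.4}). Whether the
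phase factors alone determine the potentials is not decided in [E].

For $m=1$ and $n=2$ the broken ray problem was solved in [E1] for obstacles
with enough corners to exclude trapped rays. Two smooth obstacles always trap
a ray, and the later results [IS], [IP], [JKR] are abelian and apply to one
obstacle. The survey [JR] lists the case of two smooth convex obstacles in the
plane as open even for scalar functions. Strict convexity cannot be omitted:
[IS] has counterexamples with one nonconvex obstacle, and with two obstacles
that are merely convex. Without reflections the non-abelian problem was
treated in [N], [E2] in the Euclidean case, in [PSU], [PS] on simple surfaces,
in [PSUZ] in the presence of a strictly convex function, and in [GPSU] in
negative curvature, where trapping is allowed.

The proof has three steps. In \S2 we show that the solution $u(x,v)$ of the
transport equation defined by (\ref{1.3}) is Lipschitz, in spite of the
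trapped and the tangent rays. We use Hopf's argument, and an estimate of the
set of points with short stable or unstable fronts in the manner of Sinai and
Chernov [SC]. This gives bounded variation, and a sign argument then removes
the singular part of the derivative. We do not use the ergodic theorems for
billiards, which for $n\ge3$ are proved in [BCST] for algebraic obstacles. In
\S3 we show that $u$ is analytic in $v$. The tool is the Pestov identity with
a reflecting boundary (cf. [E1], [IS], [IP]), localized in spherical harmonics
as in [GK], [GPSU] and summed with weights as in [PS1]. In [GPSU], [PS1]
negative curvature dominates the potentials. Here the metric is flat, and we
use instead the curvature of the obstacles and a Poincar\'e inequality. In \S4
we pass to complex directions, as in [N], [E2], and show by Hartogs' argument
that $u$ does not depend on $v$. Theorem \ref{t1.3} is proved in \S5.

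\section{Regularity for the transport equation.}

Let $f$ be as in Theorem \ref{t1.2}, and let $(x',s)$ be boundary normal
coordinates at $\p\Omega_0$. Solving an ordinary differential equation in $s$
we find a smooth $p_0$, supported near $\p\Omega_0$ and zero on it, such that
the one-form part of $f-(X+\A)p_0$ has no $ds$ component near $\p\Omega_0$.
Since $\frac d{dt}(c^{-1}p_0)=c^{-1}(X+\A)p_0$, we may replace $f$ by this
difference. Then $f$ vanishes to infinite order on $\p\Omega_0$. Indeed,
suppose $f=s^kf^{(k)}(x',v)+O(s^{k+1})$. On short chords parallel to a unit
tangent vector $v$ at $x'$, (\ref{1.3}) gives
$(f^{(k)}(x',v)+o(1))\int s^kdt=0$. Using $\pm v$ we get $f^{(k)}=0$.

Put $Q=\R^n\setminus\bigcup_{j=1}^r\overline{\Omega_j}$. We extend $f$ to
$\overline Q$ by zero, and $A,\Phi$ as smooth Hermitian matrices. On $\p Q$
let $\nu$ be the unit normal pointing into $Q$, and let
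$R_xv=v-2(v\cdot\nu)\nu$.

The forward ray of a point $z=(x,v)\in Q\times S^{n-1}$ is called {\it
singular} if it touches an obstacle tangentially, and then we stop it there.
Otherwise it is {\it escaping} or {\it trapped}, according as the number of
reflections is finite or infinite. The same words apply to the backward ray.
If the forward (backward) ray escapes, we define $u^+(z)$ (respectively
$u^-(z)$) by solving $\dot u+\A u=f$ along it, with $u$ continuous at the
reflections and zero for large $|t|$. Let $E$ be the set where both rays
escape. By (\ref{1.3}) we have $u^+=u^-$ on $E$. Denote the common value by
$u$.

\begin{theorem}\label{t2.1}
The set $E$ has full measure, and $u$ is equal almost everywhere to a
Lipschitz function on $\overline Q\times S^{n-1}$ such that
\begin{equation}\label{2.1}
(X+\A)u=f,\qquad u(x,R_xv)=u(x,v)\ \mbox{ on }\p Q,\qquad
u=0\ \mbox{ for }x\notin\Omega_0 .
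\end{equation}
\end{theorem}

Fix a ball $B_0$ containing the $3$-neighborhood of $\Omega_0$. From now on
rays are cut at $\p B_0$. Let $L=1+\operatorname{diam}B_0$, and let $\ell<1$
be a positive lower bound for the distances between the components of
$\p\Omega$.

A {\it Jacobi field} is the component $J(t)\perp v$ of a variation of a ray
through rays. It is affine on each leg, and at a reflection with
$\cos\varphi=|v\cdot\nu|$ it obeys the usual mirror law (see [BCST1])
\begin{equation}\label{2.2}
J_+=RJ_-,\quad J_+'=RJ_-'+KJ_+,\qquad
Kw\cdot w=2\cos\varphi\;{\rm II}(Pw,Pw).
\end{equation}
Here ${\rm II}>0$ is the second fundamental form, and $P$ projects
$v_+^\perp$ along $v_+$ onto the tangent plane. Thus $K$ is symmetric,
$K\ge C^{-1}\cos\varphi$, and $K\cos\varphi$ is a smooth function of the
point and the velocity.

\begin{lemma}\label{l2.1}
There is $\beta>0$ with the following property. Let $J\not\equiv0$ be a Jacobi
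field along a ray in $B_0$ without tangencies, with $J\cdot J'\ge0$ at $t=0$.
Then $|J|>0$ for $t>0$, and $|J|'\ge\beta|J|$ for $t\ge L$. If $J(0)=0$, the
last inequality holds for all $t>0$.
\end{lemma}

\underline{Proof.}
By (\ref{2.2}) the function $|J|$ is convex. So it is nondecreasing, and
positive for $t>0$. A piece of ray of length $L$ has at most $1+L/\ell$
reflections, and each changes $v$ by $2\cos\varphi$. Since the piece stays in
$B_0$, one of its reflections has $\cos\varphi\ge C^{-1}$. Just after this
reflection $|J|\le C|J|'$. By convexity $|J|\le(C+L)|J|'$ at the end of the
piece. If $J(0)=0$, then also $|J|\le t|J|'$.
\qed

Let ${\mathcal P}=\{x\in Q:\dist(x,\Omega_0)<2\}\times S^{n-1}$. Fix a point
of $\mathcal P$ and choose Euclidean coordinates in which it is $(0,e_n)$.
Let $\Sigma$ be a small ball about the origin in the space of
$(y,\xi)\in\R^{2n-2}$. We identify it with the section
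$x=(y,0)$, $v=(\xi,\sqrt{1-|\xi|^2})$. Let $\Sigma'$ be the ball of half the
radius. Constants may depend on $\Sigma$.

Denote by $\gamma_j(z)$ the consecutive legs of the ray through
$z\in\Sigma$, where $\gamma_0(z)$ contains $z$. The measure $dy\,d\xi$ is the
invariant measure on oriented lines, and reflections preserve it. A line
carries at most $r+1$ legs, so the set of all legs has finite measure. Each
map $z\mapsto\gamma_j(z)$ is injective and measure preserving on its domain.

For a line, let $h_i$ be the minimum along it of the signed distance to
$\p\Omega_i$ (negative inside). This is a Lipschitz function on the lines
meeting $B_0$, and it vanishes exactly on the tangent lines. By Crofton's
formula the lines with $|h_i|<\e$ have measure $O(\e)$. Let $\rho_j(z)$ be
the value of $\min(1,|h_1|,\dots,|h_r|)$ on the line of $\gamma_j(z)$. Put
$\lambda=e^{-\beta\ell}$ and
\[
\Sigma_\delta=\{z\in\Sigma':\ \rho_j(z)\ge\delta\lambda^{|j|/4}
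\mbox{ for all legs }\gamma_j(z)\}.
\]
Summing over $j$ we get
\begin{equation}\label{2.3}
|\Sigma'\setminus\Sigma_\delta|\le C\delta .
\end{equation}
In the same way the singular rays form a null set. So do the rays that escape
in one direction and are trapped in the other. To see this, take the points
that are trapped backward and escape forward after exactly $k$ reflections.
Their images under $\gamma_{-1},\gamma_{-2},\dots$ are disjoint and have equal
measures, which must therefore be zero.

We do not yet know that $u$ is bounded, so we work with
\[
\theta=\frac{(u,1)}{\sqrt{1+|u|^2}}\ \mbox{ on }E,\qquad
\theta=0\ \mbox{ outside }E .
\]
Let $\theta_0$ be the last component of $\theta$.

\begin{lemma}\label{l2.2}
There are $C,\kappa>0$ such that for every small $\delta$ and almost all pairs
$z,z'\in\Sigma_\delta$ with $|z-z'|\le\kappa\delta$,
\begin{equation}\label{2.4}
|\theta(z)-\theta(z')|\le C|z-z'|,\qquad
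|\theta_0(z)-\theta_0(z')|\le C|z-z'|\,\theta_0(z).
\end{equation}
\end{lemma}

We first derive Theorem \ref{t2.1} from this lemma. We need two facts about a
bounded function $\theta$ of locally bounded variation and the singular part
$D^s\theta$ of its derivative [AFP, Theorems 3.77 and 3.96].

(i) The restriction of $D^s\theta$ to a smooth hypersurface is the jump of
$\theta$ times the conormal times the surface measure.

(ii) If $\Psi(z,\theta)$ is smooth, with Lipschitz constant $C_0$ in $\theta$,
then $|D^s(\Psi(z,\theta))\cdot Z|\le C_0|D^s\theta\cdot Z|$ for every smooth
vector field $Z$.

\medskip
\underline{Proof of Theorem \ref{t2.1}.}
Let $F_t$ be the billiard flow. It preserves volume. Along a ray the vector
$(u,1)$ solves a homogeneous linear system. Its solution matrix $M_t(z)$ is
block triangular with unitary diagonal blocks, so
$\|M_t^{\pm1}\|\le C(1+|t|)$. Take $\chi\in C_0^\infty(0,\infty)$ with
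$\chi(1)=1$. Then
\begin{equation}\label{2.5}
\theta(z)=\Psi_t\big(z,\theta(F_tz)\big),\qquad
\Psi_t(z,\theta)=\chi(|\theta|)\frac{M_t(z)^{-1}\theta}{|M_t(z)^{-1}\theta|}.
\end{equation}
The maps $F_t$ and $\Psi_t$ are smooth near $z$ if the piece of ray from $z$
to $F_tz$ has no tangency and has its ends in $Q$. The Lipschitz constant of
$\Psi_t$ in $\theta$ is at most $C(1+|t|)^2$.

By (\ref{2.3}) and (\ref{2.4}), with dyadic $\delta$ comparable to $|h|$, we
have locally $\int|\theta(z+h)-\theta(z)|dz\le C|h|$ on $\Sigma'$. Hence
$\theta$ has locally bounded variation on $\Sigma'$, and by (\ref{2.5}) on
$\mathcal P$. We claim that $D^s\theta=0$.

Write $D^s\theta=\zeta\,\sigma$, where $\sigma=|D^s\theta|$. Since $X\theta$
is bounded, each real component $\zeta_l$ of $\zeta$ is a covector that
annihilates $X$. It is therefore a linear form on the Jacobi fields, and
\[
\zeta_l(J)=\eta_l\cdot J'-\eta_l'\cdot J
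\]
for a unique Jacobi field $\eta_l$. The right side is independent of $t$ by
(\ref{2.2}). We shall show that
\begin{equation}\label{2.6}
\sum_l\eta_l(0)\cdot\eta_l'(0)<0\qquad\sigma\mbox{-almost everywhere}.
\end{equation}
There are three cases.

If the forward ray of $z$ escapes, then $u^+$ is smooth near $z$ and almost
all nearby points lie in $E$. So $\sigma=0$ near $z$.

The points with a singular forward ray lie on countably many smooth
hypersurfaces, which are preimages of the sets $\{h_i=0\}$. If the tangency
occurs at time $t_*>0$, the conormal is $J\mapsto\nu\cdot J(t_*)$. Its Jacobi
field vanishes at $t_*$. Now (i) and Lemma \ref{l2.1} with time reversed give
(\ref{2.6}) on this set.

Finally let $\mathcal T$ be the set of points with a trapped forward ray. Put
\[
{\mathcal C}=\{x\in Q:\ \dist(x,\Omega_0)\le1,\ \dist(x,\p Q)\ge\ell/3\}
\times S^{n-1}.
\]
This is a compact subset of $\mathcal P$, so $\sigma({\mathcal C})<\infty$.
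Apply (ii) to (\ref{2.5}), taking for $Z$ the pull-backs by $F_t$ of vector
fields tangent to $S^{n-1}$. They correspond to Jacobi fields with $J(t)=0$,
on which $\zeta_l(J)=\eta_l(t)\cdot J'(t)$. Since $F_t$ is injective, we get
\[
\int_{{\mathcal T}\cap F_t^{-1}{\mathcal C}}|\eta_l(t)|\,d\sigma
\le C(1+t)^2\sigma({\mathcal C}).
\]
A leg joining two obstacles spends time at least $\ell/3$ in $\mathcal C$.
Integrating over $T\le t\le T+2L$ we obtain
\[
\int_{\mathcal T}\ \min_{T\le t\le T+2L}|\eta_l(t)|\,d\sigma\le C(1+T)^2 .
\]
By Lemma \ref{l2.1} a nonzero $\eta_l$ with $\eta_l(0)\cdot\eta_l'(0)\ge0$
grows exponentially. This can happen only on a $\sigma$-null set, and
(\ref{2.6}) follows.

The same argument for the backward rays gives (\ref{2.6}) with the opposite
sign. Hence $\sigma=0$, and $\theta\in W^{1,1}_{\rm loc}({\mathcal P})$.

The sets $\Sigma_\delta$ exhaust almost all of $\Sigma'$. So (\ref{2.4}) and
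the equation along rays give $|\nabla\theta|\le C$ and
$|\nabla\theta_0|\le C\theta_0$ locally in $\mathcal P$. Since $\mathcal P$ is
connected and $\theta_0=1$ almost everywhere for $x\notin\Omega_0$, the
continuous representative of $\theta_0$ has no zeros. Thus $E$ has full
measure and $u$ is locally Lipschitz in $\mathcal P$.

If $\dist(x,\Omega_j)<\ell/3$ for an obstacle $\Omega_j$, then by convexity
one of the half-lines $x\pm tv$ reaches $\mathcal C$ in bounded time without
reflection. Hence $\nabla u$ is bounded up to $\p Q$. The relations
(\ref{2.1}) hold along almost all rays, and so everywhere by continuity.
\qed

\medskip
\underline{Proof of Lemma \ref{l2.2}.}
{\it Step 1. Wave fronts.} Fix $N\ge1$. For $z\in\Sigma_\delta$ let $a(z)$ be
the initial point of $\gamma_{-N}(z)$, or the point of entry into $B_0$ if
this leg does not exist. Define $b(z)$ in the same way from the endpoint of
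$\gamma_N(z)$. All constants below are independent of $N$.

Consider the rays that start at $a=a(z)$, reflect at the same obstacles as the
ray of $z$, and arrive at $\Sigma$. By Lemma \ref{l2.1} the arrival point $y$
is a local coordinate on this family. Move $y$ from $y(z)$ along a segment
with unit speed. By the same lemma the corresponding Jacobi field satisfies
\begin{equation}\label{2.7}
|J|+|J'|\le C\lambda^{|j|}\quad\mbox{on the }j\mbox{-th leg},\ j\le0 .
\end{equation}
The bound on $J'$ holds because $J$ is affine and the lengths of the legs are
bounded below. So $\rho_j$ changes with speed at most $C\lambda^{|j|}$, and
\begin{equation}\label{2.8}
\rho_j\ge\tfrac12\delta\lambda^{|j|/4}\qquad\mbox{as long as }
|y-y(z)|\le\kappa_1\delta,
\end{equation}
where $\kappa_1$ is a small constant. No leg can become tangent to an
obstacle, and hence the family continues over this whole ball. It meets
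$\Sigma$ in the graph
\[
\Gamma^-(z)=\{\xi=\nabla S^-(y),\ |y-y(z)|\le\kappa_1\delta\},
\]
where $S^-$ is the length of the ray from $a$. In this family $J'=BJ$, where
the symmetric operator $B$ on $v^\perp$ is the curvature of the wave front.
Lemma \ref{l2.1} gives $B\ge\beta$. Along a leg $(B^{-1})'=I$, so $B\le C$ at
the end of each leg and on $\Sigma$. Therefore
$C^{-1}\le\nabla^2S^-\le C$. In the same way the rays ending at $b(z)$ form a
graph $\Gamma^+(z)=\{\xi=-\nabla S^+(y)\}$ with
$C^{-1}\le\nabla^2S^+\le C$.

Let $z,z'\in\Sigma_\delta$ and $|z-z'|\le\kappa\delta$ with $\kappa$ small.
The sum of $S^+$ for $z$ and $S^-$ for $z'$ is uniformly convex, and its
gradient at $y(z)$ is $O(|z-z'|)$. Its minimum, and the minimum with $z,z'$
exchanged, give unique points
\begin{equation}\label{2.9}
w\in\Gamma^+(z)\cap\Gamma^-(z'),\qquad w'\in\Gamma^+(z')\cap\Gamma^-(z),
\end{equation}
both within $C|z-z'|$ of $z$.

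{\it Step 2. Two escaping rays.} Let $z,z'\in E$, and take $N$ larger than the
numbers of their legs. We claim that on $\Gamma^-(z')$
\begin{equation}\label{2.10}
|\nabla_yu^-|\le C(1+|u^-|).
\end{equation}
Parametrize the rays by the length $t$ from $a(z')$ and differentiate
$\dot u+\A u=f$ along the family. On a leg the variation of $u$ solves the
same equation with a right side $O((|J|+|J'|)(1+|u|))$. The time of a
reflection varies at a rate at most $|J|/\cos\varphi$. The jump of $\dot u$
there is $O((1+|u|)\cos\varphi)$, since $|v_+-v_-|=2\cos\varphi$. Hence the
variation of $u$ jumps by $O(|J|(1+|u|))$. The arrival time at $\Sigma$ varies
at a bounded rate. Since $\A$ is skew-Hermitian, the homogeneous equation
preserves norms, and on the $j$-th leg $|u|$ exceeds its final value by at
most $C(1+|j|)$. Summing with (\ref{2.7}) we get (\ref{2.10}).

The same bound holds for $u^+$ on $\Gamma^+(z)$. The point $w$ belongs to $E$,
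so $u^+(w)=u^-(w)$. Consequently
$|u(z)-u(z')|\le C|z-z'|(1+|u(z)|)$, which implies (\ref{2.4}).

If $z,z'\notin E$, then (\ref{2.4}) is trivial. It remains to show that the
pairs with $z\in E$ and $z'$ trapped in both directions form a null set.

{\it Step 3. Distortion.} Let $D^-=|\det(\p a/\p\xi)|$ and
$D^+=|\det(\p b/\p\xi)|$, where $y$ is fixed and the determinants refer to
surface measure. We claim that $\log D^\pm$ varies by at most $C_\delta$ on
$\Gamma^\pm(z)$. This is the usual distortion estimate (cf. [BCST1]).

Let $\ell_j$ be the length of the $j$-th leg, the last one being cut at
$\Sigma$. Let $\widehat B_j$ and $B_j$ be the values of $B$ at its beginning
and at its end, and let $j_0$ be the index of the first leg. Since
$\xi=\p_yS^-$, while $-\p_aS^-$ is the tangential velocity $\xi_a$ at $a$, we
have
\begin{equation}\label{2.11}
D^-=|\det\p_a\p_yS^-|^{-1}=\Big|\det\frac{\p y}{\p\xi_a}\Big|
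=\frac{\ell_{j_0}^{\,n-1}}{v_n\cos\varphi_a}
\prod_{j_0<j\le0}\det(I+\ell_j\widehat B_j).
\end{equation}
Here $\varphi_a$ is the angle with the normal at $a$, and $v_n$ is taken on
$\Sigma$. Also
\[
\widehat B_j=RB_{j-1}R^{-1}+K,\qquad
B_j=(\widehat B_j^{-1}+\ell_jI)^{-1},\qquad B_{j_0}=\ell_{j_0}^{-1}I .
\]
At a reflection at either end of the $j$-th leg we have
$\cos\varphi\ge\rho_j/C$, because the signed distance is convex along the
line. At $\p B_0$ our rays are uniformly transversal. Let a dot denote the
derivative along the family. In each $v^\perp$ use an orthonormal frame moving
with speed $O(|\dot v|)$. By (\ref{2.7}) and (\ref{2.8}), the derivatives of
$\ell_j$, and of $R$, $K$ and $\log\cos\varphi$ at the beginning of the leg,
are bounded by $e_j=C\delta^{-3}\lambda^{|j|/4}$. Since
\[
\dot B_j=(I+\ell_j\widehat B_j)^{-1}\dot{\widehat B}_j
(I+\ell_j\widehat B_j)^{-1}-\dot\ell_jB_j^2
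\]
and $\widehat B_j\ge\beta$, there is $\vartheta<1$ such that
\[
\|\dot{\widehat B}_j\|\le\|\dot B_{j-1}\|+Ce_j,\qquad
\|\dot B_j\|\le\vartheta\|\dot B_{j-1}\|+Ce_j .
\]
Thus $\sum\|\dot{\widehat B}_j\|\le C\delta^{-3}$. The logarithmic derivative
of (\ref{2.11}) is then $O(\delta^{-3})$, which proves the claim.

{\it Step 4. An escaping ray and a trapped ray.} A ray without tangencies is
determined by its ends and by the sequence of obstacles it meets. Indeed, the
length of a polygon with these ends is a convex function of its vertices
$q_j$. At the ray its gradient in $q_j$ is $-2\nu\cos\varphi_j$. So the ray is
the unique minimum when the $q_j$ range over the closed obstacles.

The map $(z,z')\mapsto(w,w')$ in (\ref{2.9}) exchanges the initial points $a$
and the past obstacles of the two rays, and keeps the points $b$ and the
future obstacles. Hence it is injective. Since $a$ is constant on $\Gamma^-$
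and $b$ is constant on $\Gamma^+$, the Jacobian of $(y,\xi)\mapsto(a,b)$ has
absolute value
\[
D^-D^+\det(\nabla^2S^-+\nabla^2S^+).
\]
Thus our map is locally the restriction of a diffeomorphism. By Step 3 its
Jacobian is bounded below by a positive constant depending only on $\delta$.

Consider the pairs for which $z\in E$ has at most $N_0$ legs and $z'$ is
trapped. For $N>N_0$ the point $w$ lies in the set $Z_N\subset\Sigma$ of
points that escape forward and have a leg $\gamma_{-N}$. So these pairs have
measure at most $C_\delta|Z_N|$. The sets $Z_N$ decrease to a null set, by the
remark after (\ref{2.3}). Since $N_0$ is arbitrary, the lemma is proved.
\qed

\section{Analyticity in the direction.}

Expand the solution of (\ref{2.1}) in spherical harmonics,
$u=\sum_{k\ge0}u_k$. We regard $u_k(x,\cdot)$ as an element of the space $H_k$
of $\C^m$-valued homogeneous harmonic polynomials of degree $k$.

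\begin{theorem}\label{t3.1}
There is $\tau>0$ such that $\sup|u_k|\le Ce^{-\tau k}$ for all $k$.
\end{theorem}

In this section $|\cdot|$ and $\langle\,,\rangle$ refer to $L^2(S^{n-1})$, and
$\|\cdot\|$ and $(\,,)$ to $L^2(Q\times S^{n-1})$. We write $\|\cdot\|_\p$ for
the norm of $L^2(\p Q\times S^{n-1})$. Put $s_k=2k+n-2$. Multiplication by
$v_j$ on the sphere splits as $v_j^++v_j^-$, where $v_j^\pm:H_k\to H_{k\pm1}$
are adjoint to each other and $s_kv_j^-=\p/\p v_j$ on $H_k$. The components of
the spherical gradient on $H_k$ are
\begin{equation}\label{3.1}
\nabla_j^S=-kv_j^++(k+n-2)v_j^- .
\end{equation}
Let $X_\pm=\sum v_j^\pm\p_{x_j}$ and $L_{ij}=v_i\p_{v_j}-v_j\p_{v_i}$. At a
point of $\p Q$ take the orthonormal frame formed by $\nu$ and the principal
directions $e_\alpha$, with curvatures $\kappa_\alpha>0$. Put
$L_\alpha=L_{\alpha\nu}$ and
\[
b_k=s_{k+1}\|X_+u_k\|^2,\qquad
d_k=\|\nabla_xu_k\|^2+\int_{\p Q}\sum_\alpha\kappa_\alpha|L_\alpha u_k|^2 .
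\]

\begin{lemma}\label{l3.1}
For $k\ge1$,
\begin{gather}
b_k=s_{k-1}\|X_-u_k\|^2+d_k,\label{3.2}\\
k\|u_k\|_\p^2+k^2\|v_\nu^\pm u_k\|_\p^2\le Cd_k .\label{3.3}
\end{gather}
\end{lemma}

\underline{Proof.}
Write $h=u_k$ and $h_j=\p_{x_j}h$. We use the Fischer product on polynomials,
in which $\p_{v_j}$ is adjoint to multiplication by $v_j$. On $H_k$ it is
$N_k$ times the $L^2$ product, where $N_k=s_kN_{k-1}$. The commutation
relations give
\[
\Big|\sum v_jh_j\Big|_F^2-\Big|\sum\p_{v_j}h_j\Big|_F^2-\sum|h_j|_F^2
=\sum_{i,j}\langle L_{ij}h_i,h_j\rangle_F .
\]
Here $\sum\p_{v_j}h_j=s_kX_-h$ and $\sum v_jh_j=X_+h+(v\cdot v)X_-h$. The last
two terms are orthogonal, and $|(v\cdot v)X_-h|_F^2=2s_k|X_-h|_F^2$. Dividing
by $N_k$ we get
\[
s_{k+1}|X_+h|^2-s_{k-1}|X_-h|^2-|\nabla_xh|^2
=\sum_{i,j}\p_{x_i}\langle L_{ij}h,h_j\rangle .
\]
The integral of the right side over $Q$ is
$\int_{\p Q}\sum\langle L_\alpha h,\p_\alpha h\rangle$, where $\p_\alpha$ is
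the derivative in $x$ along $e_\alpha$. Only tangential derivatives occur, so
by mollification the integrated identity holds for Lipschitz $h$.

On $\p Q$ the polynomial $h$ is even under $R_x$, and $L_\alpha h$ is odd.
Differentiating $h(x,v)=h(x,R_xv)$ and using
$\p_\alpha\nu=\kappa_\alpha e_\alpha$, we find that the odd part of
$\p_\alpha h$ is $\kappa_\alpha L_\alpha h$. This proves (\ref{3.2}).

The operator $\sum L_\alpha^*L_\alpha$ is the difference of the Casimir
operators of $SO(n)$ and $SO(n-1)$. On $H_k$ it is at least
$k(k+n-2)-k(k+n-3)=k$. Moreover $\nabla^S_\nu=\sum v_\alpha L_\alpha$, so
(\ref{3.1}) gives $k^2|v_\nu^\pm h|^2\le\sum|L_\alpha h|^2$. This proves
(\ref{3.3}).
\qed

\medskip
\underline{Proof of Theorem \ref{t3.1}.}
For $0<\e<1$ and $N\ge1$ put
\[
\e_k=\e(1+k/N)^{-3/2},\qquad W_k=\exp(\e_0+\dots+\e_{k-1}),\qquad
\omega_k=(s_kW_k)^{1/2}
\]
for $k\ge1$, with $\e_0=\e$ and $\omega_0=\omega_1$. The sequence $W_k$ is
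bounded for fixed $N$, and $W_k\to e^{\e k}$ as $N\to\infty$. Let $\omega$ be
the operator equal to $\omega_k$ on $H_k$, and let
\[
w=\omega u,\qquad{\mathcal B}=\sum_{k\ge1}\e_kW_kb_k,\qquad
{\mathcal D}=\sum_{k\ge1}W_kd_k .
\]
Since $u$ is Lipschitz with compact support,
\begin{equation}\label{3.4}
\sum_{k\ge1}\big(k^2\|u_k\|^2+d_k+b_k/k\big)<\infty .
\end{equation}
So $\|w\|$, $\mathcal B$ and $\mathcal D$ are finite. Pairings of $w$ with its
first derivatives in $x$ are understood as sums over the harmonics. They
converge absolutely by (\ref{3.4}). The integrations by parts below are done
for the partial sums of $w$ and then passed to the limit.

Below, $C$ is independent of $\e$ and $N$, and $C_\e$ is independent of $N$.
The contribution of any range $k\le k_0(\e)$ is included in $C_\e$. Since
$\e_k\ge\e(1+k)^{-3/2}$, we have
\[
|\omega_{k\pm1}/\omega_k-1|^2\le C(\e_k^2+k^{-2})\le C\e\,\e_k
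\qquad\mbox{for }k\ge k_0(\e).
\]
By (\ref{3.2}), $\omega_k^2\|X_\pm u_k\|^2\le CW_kb_k$ for $k\ge2$. The
operator $\A$ changes the degree by at most one. Therefore
\begin{equation}\label{3.5}
\begin{gathered}
\|[X_\pm,\omega]u\|^2\le C\e{\mathcal B}+C_\e,\qquad
\|[\A,\omega]u\|^2\le C\e\|w\|^2+C_\e,\\
|([\A,\omega]u,\omega X_\pm u)|\le C\|w\|(\e{\mathcal B}+C_\e)^{1/2}.
\end{gathered}
\end{equation}
By (\ref{3.3}), $\|w\|_\p^2\le C({\mathcal D}+1)$, and
$\|v_\nu^\pm w\|_\p^2\le C+C\sum W_kd_k/k\le\e^2{\mathcal D}+C_\e$. Hence
\begin{equation}\label{3.6}
\|w\|_\p\,\|v_\nu^\pm w\|_\p\le C\e{\mathcal D}+C_\e .
\end{equation}

We first prove a Poincar\'e inequality. Since $X(x\cdot v)=1$ and $\A$ is
skew-Hermitian,
\[
\|w\|^2=-2\re\big((X+\A)w,(x\cdot v)w\big)
-\int_{\p Q}\langle v_\nu w,(x\cdot v)w\rangle .
\]
Here $(X+\A)w=[X+\A,\omega]u+\omega f$. So (\ref{3.5}) and (\ref{3.6}) give,
for small $\e$,
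\begin{equation}\label{3.7}
\|w\|^2\le C\e({\mathcal B}+{\mathcal D})+C_\e .
\end{equation}

Next we estimate ${\mathcal B}+{\mathcal D}$. Let $Y=X_+-X_-$. For $k\ge2$ the
transport equation reads $X_+u_{k-1}+X_-u_{k+1}=-(\A u)_k$. Together with
(\ref{3.2}) it gives
\begin{align*}
b_{k+1}-b_{k-1}-d_{k+1}&=s_k\big(\|X_-u_{k+1}\|^2-\|X_+u_{k-1}\|^2\big)\\
&=s_k\re\big((\A u)_k,(Yu)_k\big).
\end{align*}
Multiply by $W_k$ and sum by parts over $2\le k\le M$. By (\ref{3.4}) we can
let $M\to\infty$ along a sequence on which $b_M+b_{M+1}\to0$. Since
$W_{k+1}-W_{k-1}\ge\e_kW_k$, we obtain, using (\ref{3.5}),
\begin{equation}\label{3.8}
\begin{split}
{\mathcal B}+{\mathcal D}&\le C|\re(\omega\A u,\omega Yu)|+C\\
&\le C|\re(\A w,Yw)|+C\|w\|(\e{\mathcal B}+C_\e)^{1/2}+C .
\end{split}
\end{equation}

Write $Y=\sum T_j\p_{x_j}$, where $T_j=v_j^+-v_j^-$ is bounded and
skew-adjoint on $L^2(S^{n-1})$. Let $s$ be the operator equal to $s_k$ on
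$H_k$. By (\ref{3.1}), $sT_j=nv_j-2\nabla_j^S$. Hence
$s[v_i,T_j]=[v_i,sT_j]-[v_i,s]T_j$ is bounded. It follows that $[\A,T_j]$,
which changes the degree by at most two, has norm $O(1/k)$ on $H_k$. Now
\[
(\A w,Yw)=-\sum_j(w,\A T_j\p_{x_j}w),\qquad
\A T_j=\tfrac12(\A T_j+T_j\A)+\tfrac12[\A,T_j].
\]
The commutator contributes at most $C\|w\|({\mathcal D}+1)^{1/2}$. The other
operator is self-adjoint. After integration by parts, the real part of its
contribution is at most $C\|w\|^2+C\|w\|_\p\|T_\nu w\|_\p$ in absolute value.
So (\ref{3.8}) and (\ref{3.6}) give, for small $\e$,
\begin{equation}\label{3.9}
{\mathcal B}+{\mathcal D}\le C\|w\|^2+C_\e .
\end{equation}

For a fixed small $\e$, (\ref{3.7}) and (\ref{3.9}) bound $\|w\|$
independently of $N$. Letting $N\to\infty$ we get $\|u_k\|\le Ce^{-\e k/2}$.
The Lipschitz norm of $u_k$ grows at most polynomially in $k$. Interpolating
between these two norms we obtain the pointwise bound.
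\qed

\section{Global gauge equivalence.}

We now complete the proofs of Theorems \ref{t1.2} and \ref{t1.1}.

\begin{lemma}\label{l4.1}
The solution $u$ of (\ref{2.1}) does not depend on $v$.
\end{lemma}

\underline{Proof.}
Let $\Pi$ be an oriented two-dimensional affine plane, with a complex
coordinate $z$. The unit vectors parallel to $\Pi$ are the complex numbers
$\mu$ with $|\mu|=1$, and for them $X=\mu\p_z+\mu^{-1}\p_{\bar z}$. Since $\A$
and $f$ are affine in $v$, the vector $U=(u,1)$ satisfies in $\Pi\cap Q$ a
system
\begin{equation}\label{4.1}
\big(\p_{\bar z}+\mu^2\p_z+q(z,\mu)\big)U=0,
\end{equation}
where $q$ is a polynomial in $\mu$ with smooth matrix coefficients. On the
circle $|\mu|=1$ the function $u_k$ is a trigonometric polynomial of degree at
most $k$. By Theorem \ref{t3.1}, $U$ extends to an annulus
$e^{-\tau}<|\mu|<e^\tau$ as a continuous function holomorphic in $\mu$. The
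extension satisfies (\ref{4.1}) in the sense of distributions.

Let $\mathcal O$ be the interior, in $\Pi\cap Q$, of the set of points where
$U(z,\cdot)$ extends holomorphically to the unit disc. It is not empty, since
$u=0$ outside $\Omega_0$. We show that it is closed in $\Pi\cap Q$.

Let $z_0\in\Pi\cap Q$ be a limit point of $\mathcal O$, and fix
$e^{-\tau}<\rho<\rho'<1$. The operator $\p_{\bar z}+\mu^2\p_z$ is elliptic for
$|\mu|<1$, with fundamental solution $E_\mu=\pi^{-1}(z-\mu^2\bar z)^{-1}$. Let
$\chi$ be a cutoff with small support, equal to $1$ on a disc $D$ about $z_0$.
The equation
\[
G=I-E_\mu*(\chi qG)
\]
can be solved by a Neumann series, uniformly for $|\mu|\le\rho'$. The matrix
$G$ is invertible, holomorphic in $\mu$ and smooth in $z$, and it solves
(\ref{4.1}) in $D$. So $H=G^{-1}U$ is a holomorphic function of
$z-\mu^2\bar z$ in $D$.

Take $z_1\in{\mathcal O}$ close to $z_0$ and move the origin to $z_1$. For
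$|\mu|=\rho$ we have
\begin{equation}\label{4.2}
H(z,\mu)=\sum_{j\ge0}H_j(\mu)(z-\mu^2\bar z)^j,\qquad
|H_j(\mu)|\le C\delta^{-j},
\end{equation}
when $|z|<\delta/2$, with $\delta>0$ independent of $z_1$. Near $z_1$ the
function $H$ extends holomorphically to $|\mu|<\rho'$, and the extension
solves the same elliptic equation. Hence the coefficients
$H_j=\p_z^jH(0,\mu)/j!$ are holomorphic in this disc. By the maximum principle
the bound in (\ref{4.2}) holds for $|\mu|\le\rho$. The series therefore
extends $H$, and with it $U$, to $|\mu|\le\rho$ for all $|z|<\delta/2$. Thus
$z_0\in{\mathcal O}$.

The set $\Pi\cap Q$ is a plane minus finitely many disjoint compact convex
sets, so it is connected. Hence ${\mathcal O}=\Pi\cap Q$, that is, the
negative Fourier coefficients of $U$ on $|\mu|=1$ vanish. Reversing the
orientation of $\Pi$ we see that the positive ones vanish too. So for each $x$
the function $u(x,\cdot)$ is constant on every great circle.
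\qed

\medskip
\underline{Proof of Theorem \ref{t1.2}.}
By Lemma \ref{l4.1}, $u=p(x)$, where $p$ is Lipschitz, $p=0$ on $\p\Omega_0$
and $(X+\A)p=f$. The odd part of this equation in $v$ is
$\p_{x_j}p=f_j-iA_jp$. Hence $p\in C^\infty(\overline\Omega)$. It remains to
add the function $p_0$ from the beginning of \S2.
\qed

\medskip
\underline{Proof of Theorem \ref{t1.1}.}
We use the standard pseudo-linearization (cf. [E, (3.4)], [PSU]). On the space
of $m\times m$ matrices with the Hilbert-Schmidt product put
\[
\widehat\A\,U=\A^{(1)}U-U\A^{(2)},\qquad f=\A^{(2)}-\A^{(1)} .
\]
The operator $\widehat\A$ is skew-Hermitian and affine in $v$. Along a broken
ray the matrix $u=c^{(1)}(c^{(2)})^{-1}-I_m$ satisfies
$\dot u+\widehat\A u=f$, and it vanishes at both ends. This is (\ref{1.3}) for
$\widehat\A$. By Theorem \ref{t1.2}, $f=(X+\widehat\A)p$. So $g=I_m+p$ is
smooth, equals $I_m$ on $\p\Omega_0$, and satisfies
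\[
Xg+\A^{(1)}g-g\A^{(2)}=0 .
\]
The odd part in $v$ gives $\p_{x_j}(g^*g)=i[g^*g,A_j^{(2)}]$. Since
$\overline\Omega$ is connected, $g^*g=I_m$. The odd and even parts now give
(\ref{1.2}).
\qed

\medskip
\underline{Remark 4.1.}
We have used the Hermitian assumption in (\ref{2.5}), in (\ref{2.10}) and in
\S3. The argument does not cover general complex $A$ and $\Phi$, whose phase
factors can grow exponentially along nearly trapped rays.

\section{Singularities of the D-to-N operator.}

\underline{Proof of Theorem \ref{t1.3}.}
Let $\gamma:[0,T]\to\overline\Omega$ be a broken ray with legs
$\gamma_0,\dots,\gamma_M$. We may assume that no leg is tangent to an
obstacle, since only such rays were used above. Let $\gamma_{M+1}$ be a short
leg reflected from $\p\Omega_0$ at $\gamma(T)$. We use the geometric optics
solutions of (\ref{1.4}), as in [E, \S3]:
\[
u\sim\sum_{j=0}^{M+1}e^{ik(\psi_j(x)-t)}(a_{j0}+k^{-1}a_{j1}+\dots),
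\qquad k\to\infty .
\]
They are supported in a thin tube around the curve $(\gamma(s),1+s)$, and are
considered up to a time slightly larger than $1+T$. We take
$\psi_0=x\cdot\dot\gamma(0)$. By Lemma \ref{l2.1} the reflected phases have no
caustics. The Dirichlet data are $e^{ik(\psi_0-t)}\chi\alpha$, where
$\alpha\in\C^m$ and $\chi$ is a cutoff near $(\gamma(0),1)$. Consecutive
amplitudes are opposite on the boundary. If $\mathcal L$ is the operator in
(\ref{1.4}), the transport equations are
\[
2i\big(\p_t+\nabla\psi_j\cdot(\nabla+iA)+\tfrac12\Delta\psi_j\big)a_{jl}
={\mathcal L}a_{j,l-1},\qquad a_{j,-1}=0 .
\]
By the energy estimates the exact solution has this asymptotic expansion,
together with its derivatives. On the central ray $a_{j0}=\phi(s)c(s)\alpha$.
Here $c$ solves (\ref{1.1}) with $\Phi=0$, and the scalar $\phi\ne0$ does not
depend on the potentials. At $(\gamma(T),1+T)$ the Neumann data are
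\begin{equation}\label{5.1}
e^{ik(\psi_M-t)}\big(2i\,\p_\nu\psi_M\,(ka_{M0}+a_{M1})+n_0+O(k^{-1})\big),
\end{equation}
where $\p_\nu\psi_M\ne0$ and $n_0$ does not depend on $V$.

An operator with a smooth kernel takes our Dirichlet data to $O(k^{-\infty})$.
So the expansions (\ref{5.1}) for the two systems coincide. The terms of order
$k$ give $c^{(1)}(\gamma)=c^{(2)}(\gamma)$. By Theorem \ref{t1.1} we can
arrange that $A^{(1)}=A^{(2)}$ by a gauge transformation from $G_0(\Omega)$,
which does not change $\Lambda$. Now the amplitudes $a_{j0}$ are the same for
both systems, and on the central ray
\[
a_{j1}^{(1)}-a_{j1}^{(2)}=\frac{\phi(s)}{2i}\,c(s)
\int_0^sc^{-1}(V^{(1)}-V^{(2)})c\,ds'\ \alpha .
\]
Hence the terms of order zero in (\ref{5.1}) give
$\int_0^Tc^{-1}(V^{(1)}-V^{(2)})c\,ds=0$. This is (\ref{1.3}) for the operator
$U\mapsto i[v\cdot A,U]$ on matrices. By Theorem \ref{t1.2},
\[
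V^{(1)}-V^{(2)}=Xp+i[v\cdot A,p].
\]
The left side is even in $v$ and the right side is odd. Therefore
$V^{(1)}=V^{(2)}$.
\qed

\end{document}
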